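\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\var}{\mathop{\mathrm{Var}}}
\newcommand{\RR}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\renewcommand*{\theassumption}{\Alph{assumption}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{\bf\Large Bounds to the normal without stabilization:\\ minimal spanning trees and cluster functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Berry--Esseen bound for functionals of Poisson and binomial processes that assumes nothing about their range of dependence. It requires only that the functional be a sum of terms whose certificates, the regions that determine them, do not overlap too much. A single certificate may fill the whole window. In every dimension we obtain the rate $n^{-1/2}$, up to a power of $\log n$, for local statistics of the Euclidean minimal spanning tree with variance of order $n$. These include the degree counts and the Friedman--Rafsky statistic, for which the exponent $1/2$ is optimal. The same rate holds for sums of arbitrary bounded weights over the clusters of a random geometric or proximity graph, at criticality as well. We also characterize the combinatorial statistics of the tree that have variance of order $n$ under binomial input.
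\end{abstract}

{\renewcommand{\thefootnote}{}
\footnotetext{MSC 2020 subject classifications: 60D05, 60F05, 60K35, 62G10}
\footnotetext{Key words and phrases: minimal spanning tree, Berry--Esseen bounds, certificates, continuum percolation, Friedman--Rafsky test}}

\section{Introduction}

The minimal spanning tree $T(\mu)$ of a finite set $\mu\subseteq\RR^d$, $d\ge2$, joins $x$ and $y$ exactly when no path from $x$ to $y$ through points of $\mu$ has all its steps shorter than $\|x-y\|$. Ties between lengths are broken by a fixed lexicographic rule, and $\mu$ is \emph{generic} if there are none. Two statistics of this tree motivate our work. One is the number of vertices of a given degree. The other is the Friedman--Rafsky statistic \cite{FR}, the number of edges in the tree of two pooled samples that join points of different samples.

If only paths with two steps are allowed in the definition, the result is the relative neighborhood graph. For this and other proximity region graphs, Goldstein, Johnson and Lachi\`eze-Rey \cite{GJL} obtained the optimal rate of normal approximation. They use that the effect of a new point is confined to a ball whose radius has an exponential tail. For $T(\mu)$ the corresponding radius is governed by near-critical continuum percolation, and no comparable estimate is available.

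Write $\widetilde F=(F-\E F)/\sqrt{\var F}$, let $N$ be a standard normal variable, and let
\[
d_K(U,V)=\sup_{z\in\RR}|\P(U\le z)-\P(V\le z)|.
\]
For our two examples, Theorems~\ref{thm:main} and~\ref{thm:var} below give the following.

\begin{corollary}\label{cor:intro}
Let $d\ge2$, and let $F_n$ be one of the following.
\begin{enumerate}
\item[(a)] The number of vertices of degree $j$ in the minimal spanning tree of $n$ independent uniform points, or of a Poisson process of intensity $n$, in $[0,1]^d$. Here $j\ge1$ is any degree that occurs in the tree of some generic set.
\item[(b)] The Friedman--Rafsky statistic of two independent samples of total size $n$, each of size at least a fixed fraction of $n$, from two densities on $[0,1]^d$ that are bounded away from zero and infinity.
\end{enumerate}
Then there are constants $c,C>0$ such that, for all large $n$,
\[
\frac{c}{\sqrt n}\le d_K(\widetilde F_n,N)\le \frac{C(\log n)^9}{\sqrt n}.
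\]
\end{corollary}

Central limit theorems were proved for the length of the tree by Kesten and Lee \cite{KL} and, in the plane, by Alexander \cite{Al}, and for the degree counts by Lee \cite{Lee}. See \cite{HP,Bh} for the Friedman--Rafsky statistic and \cite{PY} for a general theory without rates. Optimal rates are known for exponentially stabilizing functionals \cite{LPS,GJL,LSY}. Beyond that class much less is known. For the length of the tree on a Poisson process, Chatterjee and Sen \cite{CS} obtained a small negative power of $n$ when $d=2$ and a negative power of $\log n$ when $d\ge3$. Lachi\`eze-Rey, Peccati and Yang \cite{LPY} extended bounds of this type to weighted lengths. These arguments pass through percolation arm probabilities, which limit the rate. Recently Su \cite{Su} proved limit theorems without stabilization for planar optimization problems, by a method specific to two dimensions. Our bounds use neither arm probabilities nor planarity.

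From now on we work in the cube $\X_n=[0,n^{1/d}]^d$, $n\ge3$, and the points carry marks.

\begin{assumption}\label{ass:input}
For some $b\ge1$, there are at most $b$ possible marks, and the process $\eta_n$ on $\X_n$ is of one of two types.

\emph{Binomial input:} $\eta_n$ consists of $n$ independent points, each with a nonrandom mark and a density between $1/(bn)$ and $b/n$. Each mark is carried by at least $n/b$ points.

\emph{Poisson input:} the points of the different marks form independent Poisson processes, with intensity functions between $1/b$ and $b$.
\end{assumption}

Our first class of functionals is
\begin{equation}\label{eq:tree}
F(\mu)=\sum_{H\subseteq T(\mu)}\psi(H),\qquad |\psi(H)|\le b\,(1+\operatorname{diam}H)^\alpha .
\end{equation}
Here $\alpha\ge0$, the sum is over subtrees with at most $r$ edges, including single vertices, and $\psi$ is any measurable function of the subtree, its locations and its marks. Two edges of $T(\mu)$ meet at an angle of at least $\pi/3$, so degrees are bounded in terms of $d$. The identity $\mathbf 1(k=j)=\sum_{i\ge j}(-1)^{i-j}\binom ij\binom ki$ therefore expresses each degree count in the form \eqref{eq:tree}, as a sum over stars. The Friedman--Rafsky statistic and the power weighted lengths have this form with $r=1$.

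For the second class, let $\G$ assign a graph to each finite marked set in $\X_n$. Call $\G$ \emph{local} if the following holds for every partition of $\X_n$ into congruent cubes of side $s\ge1$: among sets $\mu$ that meet every cube, edges have length at most $bs$, and the edges at $x$ are determined by the points of $\mu$ within distance $bs$ of $x$. For $b$ large this includes the random geometric graph of fixed radius, the $k$-nearest neighbor graph, the proximity region graphs of \cite{GJL}, and their subgraphs defined by the marks. We consider
\begin{equation}\label{eq:cluster}
F(\mu)=\sum_{H\text{ a component of }\G(\mu)}\psi(H),\qquad |\psi(H)|\le b,
\end{equation}
where $\psi$ is again only assumed to be measurable.

\begin{theorem}\label{thm:main}
Let $\eta_n$ satisfy Assumption~\ref{ass:input}, let $F_n=F(\eta_n)$, and suppose $\var F_n>0$. Then
\[
d_K(\widetilde F_n,N)\le \frac{C\sqrt n\,(\log n)^a}{\var F_n},
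\]
where $a=9+2\alpha/d$ for \eqref{eq:tree}, $a=7$ for \eqref{eq:cluster}, and $C$ depends only on $d,b,r$ and $\alpha$.
\end{theorem}

For example, the power weighted lengths of the tree on $n$ uniform points of $\X_n$ have variance at least $cn$ by \cite{KL}, so they obey a bound of order $n^{-1/2+o(1)}$ in every dimension. We have not removed the logarithmic factor, and we do not know whether Corollary~\ref{cor:intro} holds without it.

Theorem~\ref{thm:main} follows from a result in which there is no geometry. Let a measurable space be partitioned into a finite family $\Q$ of measurable \emph{cells}. A \emph{price} is a function $w\colon\Q\to[0,\infty)$, and $w(S)=\sum_{Q\in S}w(Q)$.

\begin{definition}[Load]\label{def:load}
A measurable functional $F$ of finite point configurations has \emph{load at most} $\Lambda$ if, for every price $w$, one can write $F=\sum_{S\subseteq\Q}f_S$, where $f_S(\mu)$ depends only on the restriction of $\mu$ to the cells in $S$, and
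\begin{equation}\label{eq:load}
\sum_{S\subseteq \Q}|f_S(\mu)|\,w(S)\le\Lambda\, w(\Q)\qquad\text{for all }\mu .
\end{equation}
\end{definition}

We call $S$ the \emph{certificate} of the term $f_S$. For an edge of a proximity region graph, the cells meeting its endpoints and its forbidden region form a certificate. Condition \eqref{eq:load} holds if a single decomposition satisfies $\sum_{S\ni Q}|f_S(\mu)|\le\Lambda$ for all $Q$ and $\mu$. For the minimal spanning tree we will use the freedom to choose the decomposition after seeing $w$.

\begin{theorem}\label{thm:load}
Let $F$ have load at most $\Lambda$, and let $n\ge3$. Suppose that $\eta$ consists of $n$ independent points with arbitrary laws, or that $\eta$ is a finite Poisson process and $|\Q|\le n$. If $F_n=F(\eta)$ has positive variance, then, with $C$ an absolute constant,
\[
d_K(\widetilde F_n,N)\le\frac{C\Lambda^2\sqrt n\,(\log n)^5}{\var F_n}.
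\]
\end{theorem}

The proof has three steps. First, a linear statistic summed over a certificate shows square root cancellation, however large the certificate is. This bounds the operator norm of the averaged Hessian of $F$. Cancellation of this kind was used for clusters by Aizenman, Kesten and Newman \cite{AKN}, and for decision trees by O'Donnell and Servedio \cite{OS}. Second, the Hessian bound holds under every product measure, and we deduce from this that revealing a random input changes the variance only a little. Hessian operator norms enter normal approximation in \cite{Ch}, and second level Fourier bounds valid for all restrictions of a function are exploited in \cite{RT}. Third, we reveal the inputs in random order and adapt the martingale argument of Bolthausen \cite{Bo} to a remaining variance that is itself random.

We finally turn to the variance. Call \eqref{eq:tree} \emph{combinatorial} if $\psi(H)$ is a fixed function of the isomorphism class of the marked tree $H$.

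\begin{theorem}\label{thm:var}
Let $F$ be combinatorial. Suppose that $F(A)-F(B)$ is unbounded as $A,B$ range over pairs of generic marked sets with the same number of points of each mark. Then under Assumption~\ref{ass:input} there are $c,C>0$ with $cn\le\var F(\eta_n)\le Cn$ for all large $n$.
\end{theorem}

If the hypothesis fails, the variance is plainly bounded under binomial input. Below, $c$ and $C$ denote positive constants whose values may change from line to line.

\section{Certificates}\label{sec:cert}

In this section we bound the loads of \eqref{eq:tree} and \eqref{eq:cluster}, and derive Theorem~\ref{thm:main} from Theorem~\ref{thm:load}.

Let $\Q$ be a partition of $\X_n$ into congruent cubes of side $s\ge1$, and let $1\le\ell\le n$. Call a configuration \emph{regular} if each cell contains between $1$ and $\ell$ points, at distinct locations. Given $\mu$, form the regular configuration $\mu^*$ by replacing the contents of each offending cell by one point, with a fixed mark, at its center. Put $F^*(\mu)=F(\mu^*)$. The map $\mu\mapsto\mu^*$ acts on each cell separately, so to bound the load of $F^*$ it suffices to check Definition~\ref{def:load} for $F$ on regular configurations.

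\begin{lemma}\label{lem:cluster}
For $F$ as in \eqref{eq:cluster}, the load of $F^*$ is at most $C\ell$.
\end{lemma}

\begin{proof}
For a component $H$ of $\G(\mu)$, let $S(H)$ consist of the cells within distance $bs$ of its vertices. By locality, $H$ is a component for every regular configuration that agrees with $\mu$ on $S(H)$. Hence $f_S(\mu)=\sum_{H:S(H)=S}\psi(H)$ depends only on the cells in $S$. At most $C\ell$ points lie within distance $bs$ of a cell $Q$, and components are disjoint, so $\sum_{S\ni Q}|f_S(\mu)|\le C\ell$.
\end{proof}

For a pair $e=\{x,y\}\subseteq\mu$, let $A_x(e)$ be the set of points joined to $x$ by paths with all steps shorter than $e$. Then $e\in T(\mu)$ if and only if $y\notin A_x(e)$. In that case $A_x(e)$ and $A_y(e)$ are the two clusters that $e$ merges when the edges of $T(\mu)$ are inserted in increasing order. Either cluster certifies that $e$ is an edge, and we shall use the cheaper one. The next lemma is the usual union by weight estimate.

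\begin{lemma}\label{lem:union}
For any weights $u\colon\mu\to[0,\infty)$,
\[
\sum_{e=\{x,y\}\in T(\mu)}\min\{u(A_x(e)),u(A_y(e))\}\le 2u(\mu)\log_2(2|\mu|).
\]
\end{lemma}

\begin{proof}
Assume $u(\mu)>0$, and add $u(\mu)/|\mu|$ to each weight, which only increases the left side. Each time a point belongs to the lighter of two merging clusters, the weight of its cluster at least doubles. That weight starts at $u(\mu)/|\mu|$ or more and ends at $2u(\mu)$. So each point is counted at most $\log_2(2|\mu|)$ times.
\end{proof}

\begin{proposition}\label{prop:tree}
For $F$ as in \eqref{eq:tree}, the load of $F^*$ is at most $C\ell s^\alpha\log n$.
\end{proposition}

\begin{proof}
Fix a price $w$ and a regular $\mu$, and put $\rho=2\sqrt d\,s$. Every cell is occupied, so the pairs of length at most $\rho$ form a connected graph, and all edges of $T(\mu)$ have length at most $\rho$. For $A\subseteq\mu$ let $U(A)$ be the set of cells within distance $\rho$ of $A$, and let $u(x)=w(U(\{x\}))$. Then
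\begin{equation}\label{eq:uw}
w(U(A))\le u(A)\qquad\text{and}\qquad u(\mu)\le C\ell\,w(\Q).
\end{equation}

Let $e=\{x,y\}$ have length at most $\rho$. The \emph{search from $x$} inspects one cell at a time. It always takes the first cell, in a fixed order, that it has not yet inspected and that lies within distance $\rho$ of a point it already knows to be in $A_x(e)$. It finishes after inspecting exactly the cells of $U(A_x(e))$. It has then found $A_x(e)$, and so has decided whether $e\in T(\mu)$. The search from $y$ is defined likewise.

The \emph{test of $e$} runs these two searches side by side, each paying for the cells it inspects; compare \cite{ES,CFG}. At each step it advances the search whose total payment, including its next cell, is smaller, with ties broken by a fixed rule. It stops when either search finishes. Until then the cheaper search is unfinished, so neither search ever pays more than the full cost of the cheaper one. By \eqref{eq:uw}, the cells inspected by the test have total price at most
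\begin{equation}\label{eq:test}
2\min\{u(A_x(e)),u(A_y(e))\}.
\end{equation}

For a subtree $H\subseteq T(\mu)$ with at most $r$ edges, let $S(H,\mu)$ consist of the cells containing its vertices and the cells inspected by the tests of its edges. Suppose that a regular $\mu'$ agrees with $\mu$ on $S(H,\mu)$. Then $\mu'$ contains the vertices of $H$, and the tests run identically on $\mu$ and $\mu'$. Hence $H\subseteq T(\mu')$ and $S(H,\mu')=S(H,\mu)$. It follows that
\[
f_S(\mu)=\sum_{H\subseteq T(\mu):\,S(H,\mu)=S}\psi(H)
\]
depends only on the cells in $S$, and clearly $F=\sum_Sf_S$.

We have $|\psi(H)|\le Cs^\alpha$. Since degrees are bounded, each vertex and each edge belongs to at most $C$ of the subtrees $H$. Thus \eqref{eq:test} gives
\[
\sum_S|f_S(\mu)|\,w(S)\le Cs^\alpha\Big(u(\mu)+\sum_{e=\{x,y\}\in T(\mu)}\min\{u(A_x(e)),u(A_y(e))\}\Big).
\]
Lemma~\ref{lem:union}, \eqref{eq:uw} and $|\mu|\le n^2$ complete the proof.
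\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n$ is large and $\var F_n\ge\sqrt n$. Take cells of volume between $C_0\log n$ and $2^dC_0\log n$, and let $\ell=C_1\log n$. Given $\gamma$, Chernoff's bounds let us choose $C_0$ and then $C_1$ so that $\eta_n$ is regular with probability at least $1-n^{-\gamma}$. The fourth moments of $F_n$ and $F_n^*=F^*(\eta_n)$ are bounded by a power of $n$ that does not depend on $\gamma$. So, for $\gamma$ large,
\[
\P(F_n\ne F_n^*)\le n^{-2}\qquad\text{and}\qquad \|F_n-F_n^*\|_2\le n^{-2}.
\]
The means and the standard deviations of the two variables then differ by at most $n^{-2}$, whence $d_K(\widetilde F_n,N)\le d_K(\widetilde{F_n^*},N)+Cn^{-2}$. Apply Theorem~\ref{thm:load} to $F^*$, with $\Lambda=C(\log n)^{2+\alpha/d}$ from Proposition~\ref{prop:tree} or $\Lambda=C\log n$ from Lemma~\ref{lem:cluster}. The term $Cn^{-2}$ is absorbed because $|F^*|\le Cn(\log n)^{\alpha/d}$.
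\end{proof}

\section{Functionals of small load satisfy a Berry--Esseen bound}\label{sec:BE}

In this section all constants are absolute. We write $\eps$ for a uniform element of $\{-,+\}^n$, identified with $\{-1,1\}^n$. Given two elements $x^-,x^+$ of a product of $n$ spaces, put $x^\eps=(x_1^{\eps_1},\dots,x_n^{\eps_n})$. Theorem~\ref{thm:load} rests on the following bound, which is proved at the end of the section.

\begin{proposition}\label{prop:BE}
Let $n\ge3$, and let $f$ be a measurable function on a product of $n$ spaces. Suppose that
\begin{equation}\label{eq:first}
|f(x)-f(x')|\le K\quad\text{whenever $x$ and $x'$ differ in one coordinate,}
\end{equation}
and that for all $x^-,x^+$ and all $a\in\RR^n$,
\begin{equation}\label{eq:second}
\Big|\sum_{k\ne l}a_ka_l\,\E[f(x^\eps)\eps_k\eps_l]\Big|\le K\|a\|^2 .
\end{equation}
If $X_1,\dots,X_n$ are independent and $W=f(X)$ has variance $\sigma^2>0$, then
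\[
d_K(\widetilde W,N)\le CK^2\sqrt n\,(\log n)^3/\sigma^2 .
\]
\end{proposition}

The load enters only through the next lemma.

\begin{lemma}\label{lem:cube}
Let $g\colon\{-1,1\}^n\to\RR$. Suppose that for every $w\in[0,\infty)^n$ one can write $g=\sum_{J\subseteq\{1,\dots,n\}}g_J$, where $g_J$ depends only on the coordinates in $J$ and $\sum_J|g_J|\,w(J)\le\Lambda\sum_kw_k$ pointwise. Then changing one coordinate changes $g$ by at most $2\Lambda$, and for all $a\in\RR^n$,
\[
\Big|\sum_{k\ne l}a_ka_l\,\E[g(\eps)\eps_k\eps_l]\Big|\le C\Lambda\|a\|^2\log n .
\]
\end{lemma}

\begin{proof}
The first claim follows by taking $w$ to be the indicator of the coordinate. For the second, let $\|a\|=1$ and take $w_k=a_k^2+1/n$, so that $\sum_J|g_J|\,w(J)\le2\Lambda$. Put $Z_J=\sum_{k\in J}a_k\eps_k$. Integrating out the coordinates outside $J$ shows that
\[
\sum_{k\ne l}a_ka_l\,\E[g\,\eps_k\eps_l]=\sum_{J\neq\emptyset}\E\Big[g_J\Big(Z_J^2-\sum_{k\in J}a_k^2\Big)\Big].
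\]
The terms $\sum_{k\in J}a_k^2\le w(J)$ contribute at most $2\Lambda$ in absolute value.

Divide the nonempty sets $J$ into at most $2+\log_2n$ classes $\mathcal J_j=\{J:2^{-j}<w(J)\le2^{1-j}\}$. Fix $j$, let $\lambda=2^{j/2}$, and let $\E_\pm$ denote expectation under the product measure with density proportional to $\exp(\pm\lambda\sum_ka_k\eps_k)$. For $J\in\mathcal J_j$,
\[
\E\big[|g_J|e^{\pm\lambda Z_J}\big]=\E_\pm|g_J|\prod_{k\in J}\cosh(\lambda a_k)\le e^{\lambda^2w(J)/2}\,\E_\pm|g_J|\le e\,\E_\pm|g_J| .
\]
Also $Z_J^2\le\lambda^{-2}(e^{\lambda Z_J}+e^{-\lambda Z_J})$ and $\lambda^{-2}\le w(J)$. Therefore
\[
\sum_{J\in\mathcal J_j}\E\big[|g_J|Z_J^2\big]\le e\,(\E_++\E_-)\sum_J|g_J|\,w(J)\le4e\Lambda .
\]
Summing over $j$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:load}]
For binomial input, let $f(x_1,\dots,x_n)$ be the value of $F$ on the configuration with these points. Fix $x^-,x^+$ and $w\in[0,\infty)^n$, and give the cell $Q$ the price
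\[
w'(Q)=\sum_kw_k\big(\mathbf 1(x_k^-\in Q)+\mathbf 1(x_k^+\in Q)\big).
\]
Then $w'(\Q)=2\sum_kw_k$. Let $F=\sum_Sf_S$ be the decomposition for $w'$. The value of $f_S$ at $x^\eps$ depends only on the signs indexed by the set $J(S)$ of those $k$ for which $x_k^-$ or $x_k^+$ lies in a cell of $S$, and $w(J(S))\le w'(S)$. Grouping terms by $J(S)$, we see that $g(\eps)=f(x^\eps)$ satisfies the hypothesis of Lemma~\ref{lem:cube} with $2\Lambda$ in place of $\Lambda$.

For Poisson input, take as coordinates the restrictions of $\eta$ to the cells, and add dummy coordinates if $|\Q|<n$. The hypothesis of Lemma~\ref{lem:cube} is then immediate. In both cases Proposition~\ref{prop:BE} applies with $K=C\Lambda\log n$.
\end{proof}

It remains to prove Proposition~\ref{prop:BE}. By scaling we take $K=1$ for the rest of the section. Note that $f$ is bounded, and that \eqref{eq:first} and \eqref{eq:second} persist when some coordinates are frozen. The next two lemmas hold for all $n\ge1$. For a family $\alpha=(\alpha_k)$ of random variables, write $\|\alpha\|^2=\sum_k\E\alpha_k^2$.

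\begin{lemma}\label{lem:bilinear}
Let $(X_k,\alpha_k,\beta_k)$, $1\le k\le n$, be independent triples, with $\alpha_k$ and $\beta_k$ bounded and centered. Then
\[
\Big|\sum_{k\ne l}\E[f(X)\alpha_k\beta_l]\Big|\le2\|\alpha\|\,\|\beta\| .
\]
\end{lemma}

\begin{proof}
Take two independent copies of the triples, labeled $-$ and $+$ and independent of $\eps$. Put $a_k=\alpha_k^+-\alpha_k^-$ and $b_k=\beta_k^+-\beta_k^-$. Then $\eps_ka_k=\alpha_k^{\eps_k}-\alpha_k^{-\eps_k}$, and the triples selected by $\eps$ are independent of those selected by $-\eps$. Hence, for $k\ne l$,
\[
\E[f(X)\alpha_k\beta_l]=\E[f(X^\eps)\eps_k\eps_l\,a_kb_l].
\]
Given the two copies, \eqref{eq:second} says that the symmetric matrix with zero diagonal and off-diagonal entries $\E_\eps[f(X^\eps)\eps_k\eps_l]$ has operator norm at most $1$. By the Cauchy--Schwarz inequality the sum is at most $(\sum_k\E a_k^2)^{1/2}(\sum_k\E b_k^2)^{1/2}=2\|\alpha\|\,\|\beta\|$ in absolute value.
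\end{proof}

\begin{lemma}\label{lem:variance}
Let $W=f(X)$ with $X_1,\dots,X_n$ independent, and let
\[
h_k(X_k)=\E[(W-\E W)^2\mid X_k]-\var W.
\]
Then $\|h\|\le C\sqrt n\log(en)$.
\end{lemma}

\begin{proof}
Let $\nu_k$ be the law of $X_k$. Replace each $\nu_k$ by $(1+\lambda h_k)\nu_k$, and let a dot denote the derivative at $\lambda=0$. The derivative of $\var W$ is
\[
\E\Big[(W-\E W)^2\sum_kh_k(X_k)\Big]=\|h\|^2.
\]
We bound it by interpolation. All the expectations below are polynomials in $\lambda$.

Let $(Y_j,Y_j')$ be independent pairs with marginals $\nu_j$. With probability $\rho$ the two entries of a pair are a single sample, and otherwise they are independent samples. Write $Y^{k,x}$ for $Y$ with its $k$th coordinate set to $x$. Differentiating $\E f(Y)f(Y')$ in $\rho$ gives
\[
\var W=\int_0^1\sum_kq_k\,d\rho,\qquad q_k=\E\,\mathrm{Cov}_{x\sim\nu_k}\big(f(Y^{k,x}),f(Y'^{\,k,x})\big).
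\]
Therefore
\begin{equation}\label{eq:hh}
\|h\|^2=\int_0^1\sum_{k,l}\dot q_{kl}\,d\rho,
\end{equation}
where $\dot q_{kl}$ is the derivative of $q_k$ when only $\nu_l$ is varied. We use repeatedly that $\sum_l\int|h_l|\,d\nu_l\le\sqrt n\,\|h\|$. By \eqref{eq:first} we have $|\dot q_{kk}|\le\int|h_k|\,d\nu_k$, so the diagonal terms contribute at most $\sqrt n\,\|h\|$.

Write $\rho=(1-t)^2$ with $0<t\le1$. We may generate $Y$ and $Y'$ independently given $X$, by resampling each coordinate with probability $t$. Let $\theta_j$ be the indicator that $Y_j$ is resampled. For $k\ne l$, let $G_{kl}(x,y)$ be the conditional mean given $X$ of $f$ evaluated at $Y$ with coordinates $k$ and $l$ set to $x$ and $y$. It does not depend on $X_k$ or $X_l$. Decompose
\[
G_{kl}(x,y)-\int G_{kl}(x',y)\,\nu_k(dx')=a_{kl}(x)+H_{kl}(x,y),
\]
where $H_{kl}$ has mean zero in each variable. By \eqref{eq:first}, $|a_{kl}|\le1$ and $|H_{kl}|\le2$. When only $\nu_l$ is replaced by $\nu_l^\lambda=(1+\lambda h_l)\nu_l$, we have
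\[
q_k=\E\int\Big[\rho\int(a_{kl}+H_{kl})^2\,d\nu_l^\lambda+(1-\rho)\Big(\int(a_{kl}+H_{kl})\,d\nu_l^\lambda\Big)^2\Big]d\nu_k,
\]
and so
\begin{equation}\label{eq:qdot}
\dot q_{kl}=\E\iint\big(2a_{kl}(x)H_{kl}(x,y)+\rho H_{kl}(x,y)^2\big)h_l(y)\,\nu_k(dx)\nu_l(dy).
\end{equation}
In particular $\sum_{k\ne l}|\dot q_{kl}|\le8n^{3/2}\|h\|$. We improve this when $t$ is not too small.

Consider the first term in \eqref{eq:qdot}. Let $a_k(x)$ be $\E[f(Y^{k,x})\mid X]$ minus its $\nu_k$-mean, so that $|a_k|\le1$. Averaging $a_k$ over $X_l$ gives $a_{kl}$, while $H_{kl}$ does not depend on $X_l$. We may therefore replace $a_{kl}$ by $a_k$ in \eqref{eq:qdot}. Moreover,
\[
\iint a_k(x)H_{kl}(x,y)h_l(y)\,\nu_k(dx)\nu_l(dy)=t^{-2}\,\E\big[f(Y)\,\theta_ka_k(Y_k)\,\theta_lh_l(Y_l)\mid X\big].
\]
Given $X$, apply Lemma~\ref{lem:bilinear} to the triples $(Y_k,\theta_ka_k(Y_k),\theta_kh_k(Y_k))$. The sum of the last display over $k\ne l$ is at most $2t^{-2}\sqrt{tn}\,\sqrt t\,\|h\|=2\sqrt n\,\|h\|/t$ in absolute value.

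For the second term, fix $l$ and $y$, and let
\[
\Sigma=\sum_{k:\,k\ne l}\int H_{kl}(x,y)^2\,\nu_k(dx),\qquad R=f(Y^{l,y})-\int f(Y^{l,y'})\,\nu_l(dy').
\]
Then $|R|\le1$. Given $X$, the variables $\theta_kH_{kl}(Y_k,y)$, $k\ne l$, are independent and centered, and their variances sum to $t\Sigma$. Thus
\[
t\Sigma=\E\Big[R\sum_{k:\,k\ne l}\theta_kH_{kl}(Y_k,y)\Bigm|X\Big]\le\sqrt{t\Sigma},
\]
so $\Sigma\le1/t$. The second term in \eqref{eq:qdot}, summed over $k\ne l$, is therefore at most $\sqrt n\,\|h\|/t$ in absolute value.

Since $|d\rho/dt|\le2$, equation \eqref{eq:hh} now gives
\[
\|h\|^2\le C\sqrt n\,\|h\|\int_0^1\min(n,1/t)\,dt=C\sqrt n\,\|h\|\log(en).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:BE}]
Put $L=\log n$ and $v=\sigma^2/n$. Reveal the variables $X_k$, together with their indices, in a uniformly random order. Let $\E_m$ be the conditional expectation when $m$ of them are still hidden, and let $M_m$ and $V_m$ be the conditional mean and variance of $W$. The Efron--Stein inequality gives $V_m\le m$, so $v\le1$. For $1\le m\le n$ write
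\[
\xi_m=M_{m-1}-M_m,\qquad \zeta_m=V_{m-1}-V_m .
\]

\medskip\noindent\textbf{Step 1.} \emph{The increments satisfy}
\begin{gather}
\E_m\xi_m=0,\qquad \E_m\zeta_m=-\E_m\xi_m^2,\qquad \E_m\xi_m^2\le V_m/m,\label{eq:inc1}\\
|\xi_m|\le1,\qquad |\sqrt{V_{m-1}}-\sqrt{V_m}|\le1,\qquad \E_m\zeta_m^2\le CL^2.\label{eq:inc2}
\end{gather}

The two identities are the laws of total expectation and total variance. The inequality in \eqref{eq:inc1} is Bessel's inequality for the projections of $W$ on the $m$ hidden coordinates. Freezing one coordinate changes $W$ by at most $1$ pointwise, hence changes its mean and its standard deviation by at most $1$. Finally, if $k$ is the next index, then $\zeta_m=h_k(X_k)-\xi_m^2$, where $h$ is as in Lemma~\ref{lem:variance} for the function of the $m$ hidden coordinates. Since $k$ is uniform among them, that lemma gives the last bound.

\medskip\noindent\textbf{Step 2.} \emph{There is $C_0$ such that, if $\kappa\ge C_0L^{3/2}/\sqrt v$, then}
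\begin{equation}\label{eq:Vlower}
\P(V_m+\kappa^2<vm/2)\le n^{-3}\qquad\text{for all }m.
\end{equation}

By \eqref{eq:inc1}, $\E_mV_{m-1}/(m-1)\ge V_m/m$ for $m\ge2$. Hence
\[
\frac{V_m}{m}\ge v+\sum_{i=m+1}^nd_i,\qquad\text{where}\quad d_i=\frac{\zeta_i-\E_i\zeta_i}{i-1}.
\]
The $d_i$, taken in decreasing order of $i$, are martingale differences. By \eqref{eq:inc2} we have $|\zeta_i|\le2\sqrt i$, so $|d_i|\le8/\sqrt i$, and $\E_id_i^2\le CL^2/i^2$. Freedman's inequality \cite{Fr} says that a martingale started at $0$, with increments bounded by $R$ and conditional variances summing to at most $\tau$, ever falls below $-x$ with probability at most $\exp(-x^2/(2\tau+2Rx))$. Apply it to the indices $i>m_0=\lceil C'L^3/v^2\rceil$, with $x=v/2$, $R=8/\sqrt{m_0}$ and $\tau=CL^2/m_0$. For $C'$ large this proves \eqref{eq:Vlower} when $m\ge m_0$. When $m<m_0$ we have $\kappa^2\ge vm$, provided $C_0$ is large.

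\medskip
Now fix $\kappa\ge\max(C_0,8)L^{3/2}/\sqrt v$, and put $B_m=V_m+\kappa^2$. With $N$ independent of everything else, let
\[
Z_m=M_m+\sqrt{B_m}\,N,
\]
and let $p_m$ be the density of $Z_m$. Then $Z_n$ is normal with mean $\E W$ and variance $\sigma^2+\kappa^2$, while $Z_0=W+\kappa N$.

\medskip\noindent\textbf{Step 3.} \emph{With $C$ not depending on $\kappa$, for all $z\in\RR$ and $1\le m\le n$,}
\begin{equation}\label{eq:onestep}
|\P(Z_{m-1}\le z)-\P(Z_m\le z)|\le\frac{CL^2}{m\sqrt v}\,p_m(z)+Cn^{-3}.
\end{equation}

Let $\Phi$ and $\varphi$ be the standard normal distribution function and density, and let $U(a,b)=\Phi((z-a)/\sqrt b)$. Then $\P(Z_m\le z)=\E U(M_m,B_m)$ and $\partial_bU=\frac12\partial_a^2U$. Expand $U(M_m+\xi_m,B_m+\zeta_m)$ to first order in $\zeta_m$ and second order in $\xi_m$. By the identities in \eqref{eq:inc1}, the sum of the terms in $\xi_m$, $\xi_m^2$ and $\zeta_m$ has conditional mean zero. Thus $\Delta_m=|\E_mU(M_{m-1},B_{m-1})-U(M_m,B_m)|$ satisfies
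\begin{equation}\label{eq:taylor}
\Delta_m\le\E_m\big(|\xi_m|^3+|\xi_m\zeta_m|\big)\sup|\partial_a^3U|+\E_m\zeta_m^2\,\sup|\partial_a^4U|.
\end{equation}
By \eqref{eq:inc2}, the suprema may be taken over $|a-M_m|\le1$ and $|\sqrt b-\sqrt{B_m}|\le1$.

Put $x=(z-M_m)/\sqrt{B_m}$ and $\pi_m=\varphi(x)/\sqrt{B_m}$, so that $\E\pi_m=p_m(z)$. In the range of the suprema, $x'=(z-a)/\sqrt b$ satisfies $|x'-x|\le2(1+|x|)/\kappa$. If $|x|\le8\sqrt L$, then $\varphi(x')\le C\varphi(x)$, because $\kappa\ge L$. If $|x|>8\sqrt L$, then $|x'|\ge4\sqrt L$. In either case
\[
\sup|\partial_a^3U|\le\frac{CL\,\pi_m}{B_m}+Cn^{-4},\qquad \sup|\partial_a^4U|\le\frac{CL^{3/2}\pi_m}{B_m^{3/2}}+Cn^{-4}.
\]
Step 1 and the Cauchy--Schwarz inequality give $\E_m(|\xi_m|^3+|\xi_m\zeta_m|)\le CL\sqrt{V_m/m}$. So \eqref{eq:taylor} yields
\[
\Delta_m\le C\pi_m\Big(\frac{L^2}{\sqrt{mB_m}}+\frac{L^{7/2}}{\kappa B_m}\Big)+Cn^{-3}.
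\]
When $B_m\ge vm/2$, the expression in parentheses is at most $CL^2/(m\sqrt v)$. On the complementary event we use $\Delta_m\le1$ and \eqref{eq:Vlower}. Taking expectations proves \eqref{eq:onestep}.

\medskip\noindent\textbf{Step 4.} \emph{Conclusion.}

Let $\delta=\max_md_K(Z_m,Z_n)$. We have $\varphi(x+y)+\varphi(x-y)\ge\varphi(x)$ for $|y|\le1$. Hence a normal law of variance at least $\kappa^2$ gives the interval $[z-\kappa,z+\kappa]$ mass at least $\kappa$ times its density at $z$. The same is true of a mixture of such laws, so
\[
p_m(z)\le\frac1\kappa\,\P(|Z_m-z|\le\kappa)\le\frac1\sigma+\frac{2\delta}\kappa .
\]
Summing \eqref{eq:onestep} over $m$, we find $C_1$, not depending on $\kappa$, such that
\[
\delta\le\frac{C_1L^3}{\sqrt v}\Big(\frac1\sigma+\frac{2\delta}{\kappa}\Big)+C_1n^{-2}.
\]
Choose $\kappa=\max(C_0,8,4C_1)L^3/\sqrt v$. As $\sigma\le\sqrt n$, it follows that $\delta\le C\kappa/\sigma$.

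It remains to remove the smoothing. Let $D(z)$ be the difference between the distribution functions of $W$ and $\E W+\sigma N$, and let $\Delta=\sup|D|=d_K(\widetilde W,N)$. Then $|\E D(z+\kappa N)|\le\delta$ for all $z$, and $D(z+y)\ge D(z)-y/\sigma$ for $y\ge0$. With $p=\P(|N|\le2)\ge3/4$, this gives
\[
\delta\ge\E D(z+2\kappa+\kappa N)\ge p\,D(z)-4\kappa/\sigma-(1-p)\Delta .
\]
The same bound holds with $-D(z)$ in place of $D(z)$, by shifting to the left. Taking the supremum over $z$, we get $\Delta\le2\delta+8\kappa/\sigma\le CL^3\sqrt n/\sigma^2$.
\end{proof}

\section{Variance lower bounds}\label{sec:var}

In this section we prove Theorem~\ref{thm:var} and Corollary~\ref{cor:intro}. Throughout, $F$ is combinatorial. The main observation is that a small isolated group of points contributes to $F$ almost as if it were alone, whatever the rest of the configuration may be. We use that an edge of $T(\mu)$ with both endpoints in $\mu'\subseteq\mu$ is an edge of $T(\mu')$, which is immediate from the definition.

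\begin{lemma}\label{lem:isolated}
There is a constant $C_*$, depending only on $F$ and $d$, such that
\[
|F(\mu\cup A)-F(\mu)-F(A)|\le C_*
\]
for all finite marked sets $A\subseteq B(0,1/4)$ and $\mu\subseteq\RR^d\setminus B(0,1)$.
\end{lemma}

\begin{proof}
Assume that both sets are nonempty. Every pair in $A$ is shorter than every pair joining $A$ to $\mu$. So the edges of $T(\mu\cup A)$ inside $A$ are exactly those of $T(A)$.

Let $\{a,x\}$ and $\{a',x'\}$ be distinct edges of $T(\mu\cup A)$, with $a,a'\in A$, $x,x'\in\mu$ and $\|x\|\ge\|x'\|$. Then $x\ne x'$, and the tree path from $x$ to $x'$ contains both edges. Hence $\|x-x'\|\ge\|x-a\|\ge\|x\|-1/4$. If $\vartheta$ is the angle between $x$ and $x'$, we also have $\|x-x'\|\le\|x\|-(1-\vartheta)\|x'\|$, and so $\vartheta\ge3/4$. The number $k$ of edges between $A$ and $\mu$ is therefore bounded in terms of $d$.

The remaining $|\mu|-k$ edges of $T(\mu\cup A)$ belong to $T(\mu)$. Thus $T(\mu\cup A)$ and the forest $T(\mu)\cup T(A)$ differ in fewer than $2k$ edges. In either graph, each edge lies in a bounded number of subtrees with at most $r$ edges.
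\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:var}]
Inserting a point creates only edges at that point, and destroys fewer edges than it creates. It therefore changes $F$ by a bounded amount. The upper bound follows from the Efron--Stein inequality, or from the Poincar\'e inequality for Poisson processes.

For the lower bound, choose generic $A$ and $B$, with the same number of points of each mark, such that $F(A)\ge F(B)+2C_*+1$. Scale them to lie in $B(0,1/5)$. Let $\mathcal A$ and $\mathcal B$ consist of the configurations obtained by moving each point of $A$, respectively $B$, by a distance so small that the tree is unchanged and the points stay in $B(0,1/4)$. Place at least $cn$ disjoint unit balls in $\X_n$. Call a ball \emph{active} if the restriction of $\eta_n$ to it, translated to the origin, belongs to $\mathcal A\cup\mathcal B$.

Each ball is active with probability at least $c$. This is clear for Poisson input. For binomial input, with $q=|A|$, there are at least $cn^q$ sets of $q$ indices with the right marks. Each of them forms a configuration from $\mathcal A$, with no other point in the ball, with probability at least $cn^{-q}(1-C/n)^n$.

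Condition on the set of active balls and on the points outside them. For binomial input, condition also on the indices of the points in each active ball. The configurations in the active balls are then independent. By the density bounds, each lies in $\mathcal A$ with a probability $p_i\in[c,1-c]$. Generate the configuration in ball $i$ by drawing one candidate from $\mathcal A$, one from $\mathcal B$, and an independent Bernoulli$(p_i)$ variable $\chi_i$ that selects the first when it equals $1$. Condition on the candidates as well.

By Lemma~\ref{lem:isolated}, changing $\chi_i$ from $0$ to $1$ increases $F(\eta_n)$ by at least $1$. So the conditional covariance of $F(\eta_n)$ and $\chi_i$ is at least $p_i(1-p_i)$. By Bessel's inequality the conditional variance of $F(\eta_n)$ is at least $\sum_ip_i(1-p_i)$. Taking expectations gives $\var F(\eta_n)\ge cn$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:intro}]
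Both statistics are combinatorial, and are unchanged when $[0,1]^d$ is scaled to $\X_n$. We check the hypothesis of Theorem~\ref{thm:var}. The tree of a small generic perturbation of equally spaced collinear points is a path. For the Friedman--Rafsky statistic, compare such a path with alternating marks to one with the marks in two blocks.Next let $j\ge3$ be a degree that occurs. A vertex of degree $j$ and its neighbors form a set whose tree is a star. Choose a unit vector $e$ having positive inner product with one edge of the star and negative inner product with another, both directed away from the center. Take $k$ translates of the star by $Re,2Re,\dots,kRe$, and perturb them slightly to obtain a generic set. For $R$ large, its tree consists of the $k$ stars and the closest pairs between consecutive stars. By the choice of $e$, these pairs contain no center. So the tree has at least $k$ vertices of degree $j$, whereas a path with the same number of vertices has none.

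Degree $3$ occurs for every $d\ge2$. The tree just built with $j=3$ has at least $k$ leaves and at least $k$ vertices of degree other than $2$, whereas a path has two of each. This covers $j=1$ and $j=2$.

In all cases, then, $cn\le\var F_n\le Cn$, and Theorem~\ref{thm:main} with $\alpha=0$ gives the upper bound. Since $F_n$ is integer valued, the distribution function of $\widetilde F_n$ is constant on an interval of length $(\var F_n)^{-1/2}$ inside $[-1,1]$. The normal distribution function increases by at least $c/\sqrt n$ on that interval, which gives the lower bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKN} M.~Aizenman, H.~Kesten and C.~M. Newman. Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. {\em Comm. Math. Phys.}, 111:505--531, 1987.

\bibitem{Al} K.~S. Alexander. The RSW theorem for continuum percolation and the CLT for Euclidean minimal spanning trees. {\em Ann. Appl. Probab.}, 6:466--494, 1996.

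\bibitem{Bh} B.~B. Bhattacharya. Asymptotic distribution and detection thresholds for two-sample tests based on geometric graphs. {\em Ann. Statist.}, 48:2879--2903, 2020.

\bibitem{Bo} E.~Bolthausen. Exact convergence rates in some martingale central limit theorems. {\em Ann. Probab.}, 10:672--688, 1982.

\bibitem{CFG} M.~Charikar, R.~Fagin, V.~Guruswami, J.~Kleinberg, P.~Raghavan and A.~Sahai. Query strategies for priced information. {\em J. Comput. System Sci.}, 64:785--819, 2002.

\bibitem{Ch} S.~Chatterjee. Fluctuations of eigenvalues and second order Poincar\'e inequalities. {\em Probab. Theory Related Fields}, 143:1--40, 2009.

\bibitem{CS} S.~Chatterjee and S.~Sen. Minimal spanning trees and Stein's method. {\em Ann. Appl. Probab.}, 27:1588--1645, 2017.

\bibitem{ES} S.~Even and Y.~Shiloach. An on-line edge-deletion problem. {\em J. ACM}, 28:1--4, 1981.

\bibitem{Fr} D.~A. Freedman. On tail probabilities for martingales. {\em Ann. Probab.}, 3:100--118, 1975.

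\bibitem{FR} J.~H. Friedman and L.~C. Rafsky. Multivariate generalizations of the Wald--Wolfowitz and Smirnov two-sample tests. {\em Ann. Statist.}, 7:697--717, 1979.

\bibitem{GJL} L.~Goldstein, T.~Johnson and R.~Lachi\`eze-Rey. Bounds to the normal for proximity region graphs. {\em Stochastic Process. Appl.}, 128:1208--1237, 2018.

\bibitem{HP} N.~Henze and M.~D. Penrose. On the multivariate runs test. {\em Ann. Statist.}, 27:290--298, 1999.

\bibitem{KL} H.~Kesten and S.~Lee. The central limit theorem for weighted minimal spanning trees on random points. {\em Ann. Appl. Probab.}, 6:495--527, 1996.

\bibitem{LPY} R.~Lachi\`eze-Rey, G.~Peccati and X.~Yang. Quantitative two-scale stabilization on the Poisson space. {\em Ann. Appl. Probab.}, 32:3085--3145, 2022.

\bibitem{LSY} R.~Lachi\`eze-Rey, M.~Schulte and J.~E. Yukich. Normal approximation for stabilizing functionals. {\em Ann. Appl. Probab.}, 29:931--993, 2019.

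\bibitem{LPS} G.~Last, G.~Peccati and M.~Schulte. Normal approximation on Poisson spaces: Mehler's formula, second order Poincar\'e inequalities and stabilization. {\em Probab. Theory Related Fields}, 165:667--723, 2016.

\bibitem{Lee} S.~Lee. The central limit theorem for Euclidean minimal spanning trees I. {\em Ann. Appl. Probab.}, 7:996--1020, 1997.

\bibitem{OS} R.~O'Donnell and R.~A. Servedio. Learning monotone decision trees in polynomial time. {\em SIAM J. Comput.}, 37:827--844, 2007.

\bibitem{PY} M.~D. Penrose and J.~E. Yukich. Central limit theorems for some graphs in computational geometry. {\em Ann. Appl. Probab.}, 11:1005--1041, 2001.

\bibitem{RT} R.~Raz and A.~Tal. Oracle separation of BQP and PH. {\em J. ACM}, 69(4), 2022.

\bibitem{Su} Z.-Y. Su. A boundary comparison method for Gaussian fluctuations in planar Euclidean optimization. arXiv:2611.31241, 2026.

\end{thebibliography}

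\end{document}
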